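\documentclass[11pt, letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\frakS}{\mathfrak{S}}
\newcommand{\frakD}{\mathfrak{D}}
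\newcommand{\fraka}{\mathfrak{a}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\pot}[1]{[\![#1]\!]}
\newcommand{\rpot}[1]{(\!(#1)\!)}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\jac}{jac}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Kil}{Kil}
\DeclareMathOperator{\KS}{KS}

\begin{document}

\title{Stable reduction of Shimura varieties at level $\Gamma(p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shimura varieties with principal level at an unramified prime $p$ are shown to have stable reduction, in the sense of Koll\'ar--Shepherd-Barron and Alexeev, relative to their smooth model of hyperspecial level. This holds in every dimension, for data of abelian type at all such $p$ and for exceptional data at large $p$. For Satake compactifications of Siegel varieties, and for compact Shimura varieties of Hodge type with simple adjoint group, we obtain projective stable models, which depend only on the underlying variety. The main input is a sharp Schwarz lemma for $p$-adic polydiscs, proved by folding geodesics in a building in characteristic $p$.
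\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The reduction of modular curves at a prime $p$ was worked out one level at a time. They are smooth at level prime to $p$, and semistable at level $\Gamma_0(p)$ by Deligne--Rapoport \cite{DR73}. At level $\Gamma(p)$ they acquire, after a ramified base change, a stable model built from Igusa and Deligne--Lusztig curves, see \cite{KM85,BW04,EP19}. In higher dimension, the first step is due to Kisin \cite{Kis10}. The second became the theory of local models, where Gleason--Louren\c{c}o \cite{GL24}, building on \cite{AGLR22}, proved normality and reducedness of the special fiber for every group and every prime. The third step has remained open. Chai--Norman \cite{CN90} observed that the level structures of Katz--Mazur break down for formal groups of dimension two. The closest results known to us are Yoshida's model in the Lubin--Tate case \cite{Yos10}, Takaya's special affinoids and integral models at depth zero \cite{Tak25}, and the models of Pappas--Rapoport at levels of type $\Gamma_1(p)$ \cite{PR26}; see also the introduction of \cite{Tem26}. Here we carry out the third step, in the following setting.

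\begin{definition}\label{defn_setup}
Put $k=\overline{\mathbb{F}}_p$, $W=W(k)$ and $F=W[1/p]$, with $v(p)=1$. The letter $L$ always stands for a finite extension of $F$. Let $S$ be a Shimura variety over $F$ of dimension $d$, attached to a datum $(\mathbf{G},\mathbf{X})$ and to a level that is hyperspecial at $p$ and small away from $p$. We assume that $S$ has an integral canonical model in the sense of \cite{MY26} which is a scheme, and call it $\calS$. By loc.~cit., this is always so for data of abelian type, and it is so for any datum if $p$ is large.

Let $\calG$ be the reductive $\Z_p$-model of the cuspidal quotient $\mathbf{G}^c$, let $G=\calG_{\Fp}$, and let $S(p)\to S$ be the $G(\Fp)$-torsor of principal level $p$. Fix a maximal torus, a Borel and a parabolic subgroup $T\subset B\subset Q$ of $G$, with Levi decomposition $Q=N\rtimes M$. Fix also a subgroup $H\subset Q(\Fp)$ that contains $N(\Fp)$ with index prime to $p$, and put $S_H=H\backslash S(p)$.
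\end{definition}

The main case is $Q=G$ and $H=1$. For $Q=B$ one gets the Iwahori and pro-$p$ Iwahori levels.

The higher-dimensional analogue of a stable curve was found by Koll\'ar--Shepherd-Barron and Alexeev \cite{KSB88,Ale96}. We call a normal flat $O_L$-scheme $\calY$ of finite type \emph{locally stable} if $\calY_k$ is reduced, $K_\calY$ is $\Q$-Cartier, and $(\calY,\calY_k)$ is log canonical. The last condition means that every prime divisor on a normal birational model over $\calY$ has discrepancy at least $-1$. We call $\calY$ \emph{stable} (resp.\ \emph{stable over $\calS$}) if in addition it is projective over $O_L$ (resp.\ over $\calS$) with $K_\calY$ relatively ample.

In residue characteristic $0$, stable models come from semistable reduction and the minimal model program. These tools are missing in mixed characteristic outside low dimensions, see \cite{BMP23}. We shall instead guess the canonical sheaf, and check the guess with the criterion below. Write $O_L\pot{\epsilon}=O_L\pot{\epsilon_1,\dots,\epsilon_d}$.

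\begin{lemma}\label{lem_criterion}
Let $\calY$ be a normal flat $O_L$-scheme of finite type and relative dimension $d$, with reduced special fiber and log canonical generic fiber. Let $\calL$ be an invertible sheaf of rational $m$-canonical forms that equals $\calO(mK_\calY)$ on the generic fiber. Assume the following, where $L'/L$ denotes a finite extension.
\begin{enumerate}
\item[(a)] If $\calZ$ is smooth over $O_{L'}$ and $\calZ\to\calY_{O_{L'}}$ is an open immersion on generic fibers, then sections of $\calL$ pull back to regular forms on $\calZ$.
\item[(b)] Every component of $\calY_k$ has a smooth point through which passes a map $\Spec O_{L'}\pot{\epsilon}\to\calY$ such that a generator of $\calL$ pulls back at $\epsilon=0$ to a unit times $(d\epsilon_1\wedge\dots\wedge d\epsilon_d)^m$.
\end{enumerate}
Then $\calL=\calO(mK_\calY)$ and $\calY$ is locally stable.
\end{lemma}

\begin{proof}
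Near a smooth point of $\calY_k$ we have $\calL=\pi_L^j\,\calO(mK_\calY)$, where $\pi_L$ is a uniformizer. Condition (a) gives $j\geq0$ and (b) gives $j\leq0$. This proves the first claim.

Let $D$ be a vertical prime divisor on a normal birational model $\calZ\to\calY$. Write $e$ for its multiplicity in $\calZ_k$ and $a$ for its coefficient in $K_{\calZ/\calY}$. We need $a\geq e-1$. By the reduced fiber theorem \cite{BLR95}, \cite[Lemma 2.13]{dJ96}, there is a Galois extension $L'/L$ for which the normalization $\calZ'$ of $\calZ_{O_{L'}}$ has reduced special fiber. For this proof only, scale valuations so that $v(\pi_L)=1$. If $D'\subset\calZ'$ lies over $D$, then (a) says that
\[
a/e+v(\frakD_{D'/D})-v(\frakD_{L'/L})\geq0,
\]
where $\frakD$ denotes the different. For a separable extension of complete discretely valued fields with uniformizers $\pi'$ and $\pi$, the infimum of $v(\Tr x)-v(x)$ equals $v(\frakD)+v(\pi')-v(\pi)$, by \cite[III, Proposition 7]{Ser79}. On $L'$, the map $\Tr_{L'/L}$ is the sum of the local traces at the various $D'$. Since $\pi_{L'}$ is a uniformizer at each of them, some $D'$ satisfies $v(\frakD_{D'/D})-1/e\leq v(\frakD_{L'/L})-1$. Hence $a\geq e-1$.
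\end{proof}

The guess comes from tilting. Call a point of $S_H(\bar F)$ \emph{integral} if its image extends to $\calS(O_{\bar F})$. At an integral point $z$, the level structure trivializes the Breuil--Kisin--Fargues module modulo $p$ over $\Cp^\flat$, but not over $O_{\Cp^\flat}$. In Definition~\ref{defn_psi} we measure this defect by a rational number $\psi(z)$.

\begin{theorem}\label{thm_main}
For $L$ large enough, $S_{H,L}$ has a unique model $\calY$ that is stable over $\calS$, and its formation commutes with finite extensions of $L$. One has $K_\calY=K_\calS+\Psi$, where $\Psi$ is the vertical $\Q$-Cartier divisor whose local equation has valuation $\psi(z)$ at every integral point $z$.
\end{theorem}

In the following cases the reference to $\calS$ can be removed, so that the model is an invariant of the abstract variety.

\begin{theorem}\label{thm_projective}
\leavevmode
\begin{enumerate}
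\item If $(\mathbf{G},\mathbf{X})$ is of Hodge type, $\mathbf{G}^{\mathrm{ad}}$ is $\Q$-simple and $\calS$ is proper, then $\calY$ is stable.
\item For every prime $p$ and every genus $n\geq2$, the Satake compactification of the Siegel variety $S(p)$ has a unique stable model over $O_L$, for $L$ large enough.
\end{enumerate}
\end{theorem}

For the Siegel variety $S(p)$ the function $\psi$ is elementary. In terms of the degree of Fargues \cite{Far10}, its value at an abelian variety $A$ is
\begin{equation}\label{eq_siegel}
\psi=\frac{n(n+1)}{2}-\min_{H_\bullet}\,\sum_{i=1}^n\deg H_i ,
\end{equation}
where $H_1\subset\dots\subset H_n$ runs over the complete isotropic flags in $A[p]$. At Iwahori level, $\calY$ turns out to be the usual moduli scheme of chains of isogenies, see Proposition~\ref{prop_iwahori}. So stable reduction does continue the theory of local models to level $\Gamma(p)$.

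\begin{remark}
We do not treat level $p^2$ or ramified groups. We also do not determine the smallest $L$ or list the components of $\calY_k$, and we do not prove that $\calY_k$ satisfies Serre's condition $S_2$.
\end{remark}

Here is an outline of the proof. As in \cite{GL24}, we study the model through its tubes and never write down equations. The tube of a smooth point of $\calY$ is an open polydisc, so we look for the largest polydisc in $S_H$ through a given point $z$, measuring size by the Jacobian of the map to $\calS$. This is the $p$-adic version of the Eisenman--Kobayashi volume \cite{Kob98}. Theorem~\ref{thm_schwarz} says that the smallest possible valuation of the Jacobian is exactly $\psi(z)$. The lower bound gives condition (a) of Lemma~\ref{lem_criterion}, and its sharpness gives (b).

To prove this Schwarz lemma, we use Ito's classification \cite{Ito23a,Ito23b} to turn polydiscs into Breuil--Kisin modules. Modulo $p$, a level structure produces a triangle in the building of $G$, with one side of minuscule type $\mu$ and two sides related by Frobenius. Because Frobenius has derivative zero, only one vertex moves to first order. Its possible positions are cut into smooth cells by folding the side of type $\mu$, following the path models of Gaussent--Littelmann \cite{GaL05} and Kapovich--Millson \cite{KaM08}. The Jacobian of a cell depends only on the endpoints of its path, through the formula familiar from Mirkovi\'c--Vilonen \cite{MV07}. Finally, an approximation argument on a perfectoid cover shows that $\psi$ comes from a fractional ideal, and $\calY$ is its normalized blow-up. Blow-ups of Hodge--Tate ideals of a similar kind were used by Pilloni--Stroh \cite{PS16}.

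\section{Combinatorics of folded geodesics}\label{sec_cells}

This section takes place in characteristic $p$. Let $t=u^e\in k\pot{u}$ for some $e\geq1$, and normalize $v(t)=1$. We allow ourselves to replace $u$ by one of its roots, which gives a meaning to $t^\nu=\nu(t)$ for any given $\nu\in X_*(T)_\Q$. Write $\varphi$ for the Frobenius of $G$, $U$ for the unipotent radical of $B$, and $\rho$ for the half sum of the positive roots. For a $t$-torsion free $k\pot{u}$-algebra $R$, we consider the group
\[
Q^\circ(R)=N(R[1/t])\cdot M(R).
\]

Let $V=\bigwedge^{\dim U}\Lie G$, and let $V_M\subset V$ be the $M$-submodule generated by the line $\det\Lie U$. Both are defined over $\Fp$. The group $N$ acts trivially on $V_M$, and the weights of $V_M$ are obtained from $2\rho$ by subtracting positive roots of $M$. For a point $g$ of $G$ over a valued field, put
\[
\ell_Q(g)=-\tfrac12\min\{v(f)\mid f\text{ is a matrix entry of }g^{-1}\colon V_M\to V\}.
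\]
This is invariant under $Q^\circ$ on the left and under integral points of $G$ on the right, and $\ell_Q(\varphi(g))=p\,\ell_Q(g)$. Let $\kappa/k$ be a field extension. By the Iwasawa and Cartan decompositions, any $g\in G(\kappa\rpot{u})$ lies in $Q^\circ(\kappa\pot{u})\,t^\lambda\,G(\kappa\pot{u})$ for a unique $M$-dominant $\lambda\in X_*(T)_\Q$, and then
\begin{equation}\label{eq_ell}
\ell_Q(g)=\langle\rho,\lambda\rangle .
\end{equation}

\begin{lemma}\label{lem_max}
For $g\in G(k\rpot{u})$ we have $\ell_Q(g)=\max_{\gamma\in M(\Fp)}\ell_B(\gamma g)$.
\end{lemma}

\begin{proof}
The inequality $\geq$ is clear from the definition. We may assume that $g=\tau t^\lambda$ with $\tau\in M(k\pot{u})$. Equality holds as soon as $\gamma\tau$ lies in the big cell $(B\cap M)(U^-\cap M)$, because conjugation by $t^{-\lambda}$ preserves integral points of $U^-\cap M$. On the simply connected cover $M^{\mathrm{sc}}$ of $M^{\mathrm{der}}$, the big cell is the non-vanishing locus of a matrix coefficient of the Steinberg module. That module is irreducible under $M^{\mathrm{sc}}(\Fp)$ by \cite{Ste63}, so the rational translates of the big cell cover $M$.
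\end{proof}

Let $\mu\in X_*(T)$ be dominant and minuscule. Let $P_\mu$ be the parabolic subgroup containing $T$ whose roots are the $\alpha$ with $\langle\alpha,\mu\rangle\leq0$, and put $\Fl=G_k/P_\mu$.

\begin{proposition}\label{prop_cells}
Let $z\in\Fl(\kappa\pot{u})$, let $\nu\in X_*(T)_\Q$ be $M$-dominant, and let $r\in\Q_{\geq0}$. After replacing $u$ by a root, there are an open subscheme $C\subset\Fl_{k\pot{u}}$, a $k\pot{u}$-morphism $c\colon C\to\Fl_{k\pot{u}}$ with $z\in c(C(\kappa\pot{u}))$, and an $M$-dominant $\lambda\in X_*(T)_\Q$ with the following properties.
\begin{enumerate}
\item If $R$ is a $t$-torsion free $k\pot{u}$-algebra and $h\in G(R)$ lifts a point of $c(C(R))$, then $t^\nu h\,t^{r\mu}\in Q^\circ(R)\,t^\lambda\,G(R)$.
\item The cokernel of $dc$ is killed by $t^r$, and $\det dc$ is a unit times $t^{\langle\rho,\nu+r\mu-\lambda\rangle}$.
\end{enumerate}
\end{proposition}

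\begin{proof}
The condition in (1) does not depend on the lift $h$, since $t^{-r\mu}P_\mu(R)t^{r\mu}\subset G(R)$.

For a Weyl conjugate $\mu'=w\mu$, the root groups with $\langle\alpha,\mu'\rangle=1$ commute. Let $U^+_{\mu'}$ and $U^-_{\mu'}$ be the products of those with $\alpha>0$ and $\alpha<0$, respectively. Then $U^+_{\mu'}U^-_{\mu'}\dot wP_\mu/P_\mu$ is an open chart of $\Fl$. In it, the Schubert cell of $\mu'$ is $U^+_{\mu'}\dot wP_\mu/P_\mu$, of codimension
\[
\dim U^-_{\mu'}=\langle\rho,\mu-\mu'\rangle,
\]
and the remaining points lie in cells of smaller codimension. We argue by induction on the codimension of the cell $\mu'$ that contains the reduction of $z$.

Write $z=y^+y^-\dot w$ in this chart. Let $s\in[0,r]$ be maximal such that $\nu'=\nu+s\mu'$ is $M$-dominant and $y^-\equiv1$ modulo $t^s$. It is a rational number. Let $\delta$ be the endomorphism of the chart that multiplies the coordinates of $U^-_{\mu'}$ by $t^s$, that is, conjugates this factor by $t^{s\mu'}$. Then $z=\delta(z')$ for a point $z'$ over $\kappa\pot{u}$. For any $R$-point $x^+x^-\dot w$ of the chart we have
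\begin{equation}\label{eq_step}
t^\nu\,x^+\,(t^{s\mu'}x^-t^{-s\mu'})\,\dot w\,t^{r\mu}
=(t^\nu x^+t^{-\nu})\,(t^{\nu'}x^+t^{-\nu'})^{-1}\cdot t^{\nu'}\,x^+x^-\dot w\,t^{(r-s)\mu}.
\end{equation}
The first two factors on the right lie in $Q^\circ(R)$, because $\nu$ and $\nu'$ are $M$-dominant.

We claim that the proposition holds for $(z',\nu',r-s)$. If $s=r$, which is automatic in codimension $0$, take the identity map and $\lambda=\nu'$. If $z'$ reduces into a cell of smaller codimension, use the induction hypothesis. Otherwise, the maximality of $s$ provides a simple root $\alpha$ of $M$ with $\langle\alpha,\nu'\rangle=0$ and $\langle\alpha,\mu'\rangle=-1$. Then $\dot s_\alpha z'$ reduces into the cell of $s_\alpha\mu'=\mu'+\alpha^\vee$, whose codimension is one less. Since $\dot s_\alpha\in M(k)$ commutes with $t^{\nu'}$, we can apply the induction hypothesis to $\dot s_\alpha z'$ and translate back.

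Let $c'$ and $\lambda$ be given by the claim, and put $c=\delta\circ c'$ on the preimage of the chart. Property (1) follows from \eqref{eq_step}. Property (2) follows because $d\delta$ has cokernel killed by $t^s$ and determinant $t^{s\langle\rho,\mu-\mu'\rangle}$.
\end{proof}

\section{A Schwarz lemma}\label{sec_schwarz}

We first recall what is needed about $\calS$. Choose a uniformizer $\pi$ of $L$, with Eisenstein polynomial $E(u)$ of degree $e$. The rings $\frakS_0=W\pot{u}$ and $\frakS=W\pot{u,\epsilon}$ are prisms for the ideal $(E)$ and the Frobenius lift that raises all variables to the $p$-th power. Modulo $p$, the polynomial $E$ becomes $t=u^e$. Replacing $u$ by a root defines a map of prisms, and amounts to adjoining a root of $\pi$ to $L$.

By \cite{IKY23,MY26}, the $p$-adic completion $\widehat{\calS}$ is formally \'etale over the stack of prismatic $F$-gauges with $\calG$-structure, compatibly with the canonical $\calG(\Z_p)$-local system. Over a complete regular local ring with residue field $k$, such $F$-gauges are equivalent to Breuil--Kisin modules with $\calG$-structure, by \cite[Theorem 1.2.1]{Ito23a} and \cite[\S1.1]{Ito23b}. We use these results in the following form.

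\begin{enumerate}
\item[(P1)] A bounded prism $(A,(E))$ with a map $\Spf A/E\to\widehat{\calS}$ functorially determines a $\calG$-torsor $\calP_A$ and an isomorphism $Y\colon\calP_A[1/E]\to\varphi^*\calP_A[1/E]$, the inverse of Frobenius. If $A$ is complete local with residue field $k$, then $\calP_A$ is trivial and $Y\in\calG(A)\mu(E)\calG(A)$. Here $\mu$ is a fixed dominant minuscule cocharacter with $\langle2\rho,\mu\rangle=d$. A change of trivialization by $b$ replaces $Y$ with $\varphi(b)^{-1}Yb$.
\item[(P2)] If $A$ is perfect, tilting identifies the $\calG(\Z_p)$-local system on $(A/E)[1/p]$ with the torsor of trivializations $g$ of $\calP_A$ over $A[1/E]^\wedge_p$ that satisfy $g=\varphi(g)Y$.
\item[(P3)] For $A=\frakS_0$ or $A=\frakS$, the lifts to $A/E$ of a point of $\calS(k)$ correspond bijectively to the isomorphism classes of deformations to $A$, of type $\mu$, of the pair $(\calP_W,Y)$.
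\end{enumerate}

By (P2) for $A=W(O_{\Cp^\flat})$, an integral point $z$ of $S(p)$ defines a coset $g_z\in G(\Cp^\flat)/G(O_{\Cp^\flat})$.

\begin{definition}\label{defn_psi}
We put
\[
\psi(z)=\psi_Q(z)=\frac d2+(p-1)\,\ell_Q(g_z).
\]
This is invariant under $Q(\Fp)$, so it is a function on the integral points of $S_H$. A \emph{disc} in $S_H$ is a map $f\colon\Spec O_L\pot{\epsilon}\to\calS$ together with a lift of its restriction to $\Spec O_L\pot{\epsilon}[1/p]$ to $S_H$. Its \emph{center} is the image of $\epsilon=0$, and $\jac(f)\in\Q\cup\{\infty\}$ is the valuation of $\det df$ at $\epsilon=0$.
\end{definition}

\begin{theorem}\label{thm_schwarz}
Let $z$ be an integral point of $S_H$. Every disc $f$ with center $z$ satisfies $\jac(f)\geq\psi(z)$. Equality holds for some disc on whose $\bar F$-points $\psi$ is constant.
\end{theorem}

Two lemmas prepare the proof. The flag variety $\Fl$ lifts to $W$. For $h\in\calG(\frakS)$, we let $J(h)$ be the $d\times d$ matrix over $\frakS$ whose columns are the classes of $h^{-1}\partial h/\partial\epsilon_i$ modulo $\Lie P_\mu$. It is the Jacobian matrix of the point $hP_\mu\in\Fl(\frakS)$.

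\begin{lemma}\label{lem_KS}
Let $x\in\calS(O_L)$, and trivialize $\calP_{\frakS_0}$, with matrix $Y_0$.
\begin{enumerate}
\item Every $Y\in\calG(\frakS)\mu(E)\calG(\frakS)$ with $Y|_{\epsilon=0}=Y_0$ is the matrix of a map $f\colon\Spec O_L\pot{\epsilon}\to\calS$ extending $x$, in a trivialization extending the given one.
\item If such a map $f$ has matrix $Y=h\mu(E)b$, then $\jac(f)$ is the valuation of $\det J(h)$ at $(u,\epsilon)=(\pi,0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (P3), we get a map $f$ with matrix $Y$, and it restricts to $x$. The two trivializations over $\frakS_0$ differ by some $b\equiv1$ modulo $u$ with $b=Y_0^{-1}\varphi(b)Y_0$. As $E$ is invertible in $F\pot{u}$, iteration gives $b=1$. This proves (1).

For (2), let $\theta\in\calS(O_L[\varepsilon])$ be a tangent vector at $x$, where $\varepsilon^2=0$. Evaluate $\calP$ on the prism $\frakS_0[\varepsilon]$ with $\varphi(\varepsilon)=0$, extend the trivialization, and write the matrix as $h_\theta\mu(E)b_\theta$. The point $h_\theta P_\mu\in\Fl(O_L[\varepsilon])$ does not depend on the factorization, because $\calG\cap\mu(E)\calG\mu(E)^{-1}$ reduces into $P_\mu$ modulo $E$. It does not depend on the extension either, because $\varphi(b)=1$ whenever $b\equiv1$ modulo $\varepsilon$. We thus get a map $\KS$ from $T_x\calS$ to a tangent space of $\Fl_{O_L}$. Both are free $O_L$-modules of rank $d$.

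For any $c_i\in\frakS_0$, the substitution $\epsilon_i\mapsto c_i\varepsilon$ is a map of prisms $\frakS\to\frakS_0[\varepsilon]$. Hence $\KS\circ df$ is the linear map with matrix $J(h)(\pi,0)$. Taking for $f$ the formal neighborhood of $x$, we see that $\KS$ is linear. Write $Y_0=h_0\mu(E)b_0$ and apply (1) to $h_0\,y(\epsilon)\,\mu(E)b_0$, where $y(\epsilon)$ has coordinates $\epsilon_i$ in the root groups with $\langle\alpha,\mu\rangle=1$. This shows that $\KS$ is surjective. So it is an isomorphism, and (2) follows.
\end{proof}

From now on $R=\frakS/p=k\pot{u,\epsilon}$. A \emph{level structure} for $Y$ is a coset $N(R[1/t])\,g$, with $g\in G(R[1/t])$, such that
\begin{equation}\label{eq_level}
\varphi(g)Y\in N(R[1/t])\,g .
\end{equation}
The same definition applies over $k\pot{u}$.

\begin{lemma}\label{lem_level}
Let $H=N(\Fp)$, let $f\colon\Spec O_L\pot{\epsilon}\to\calS$ have matrix $Y$, and let $z\in S_H(L)$ lie over its center. Then $z$ defines a level structure $g_0$ for $Y_0$, and the discs over $f$ with center $z$ correspond to the level structures $g$ for $Y$ that extend $g_0$. At each $\bar F$-point of such a disc, $\psi$ is computed by a specialization of $g$.
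\end{lemma}

\begin{proof}
Let $A_j=O_L[\pi^{1/p^j}]\pot{\epsilon^{1/p^j}}$, and let $A_\infty$ be the $p$-adic completion of the union of these rings. It is the perfectoid ring attached to the perfection of $\frakS$, and its tilt is the completed perfection of $R$. By tilting and \cite[Proposition 5.4.53]{GR03}, the rings $\bigcup_jA_j[1/p]$, $A_\infty[1/p]$ and $R[1/t]$ have the same finite \'etale covers. By Lang's theorem for $N$, the quotient of the cover $\{g=\varphi(g)Y\}$ by $N(\Fp)$ is the subscheme of $N\backslash G$ defined by \eqref{eq_level}. So (P2) identifies level structures with sections of $S_H$ over $\bigcup_jA_j[1/p]$, and likewise at $\epsilon=0$. Every $\bar F$-point of the disc lifts to a $\Cp$-point of $A_\infty$, which gives the last assertion.

It remains to see that a section over $A_j[1/p]$ passing through $z$ descends to $A_0[1/p]$. It maps $\Spec A_j[1/p]$ onto a connected component $Z$ of $f^*S_H$. The source has only one point over $\epsilon=0$, so the fiber of $Z$ there is the rational point $z$. Thus the \'etale cover $Z$ has degree one.
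\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_schwarz}]
By Abhyankar's lemma, a Galois cover of $O_L\pot{\epsilon}[1/p]$ of degree prime to $p$ splits after enlarging $L$. We may therefore assume $H=N(\Fp)$.

\emph{The inequality.} Take a disc $f$ with center $z$, matrix $Y=h\mu(E)b$ and level structure $g$. Let $\kappa$ be the fraction field of $k\pot{\epsilon}$, so that $R\subset\kappa\pot{u}$. Write $g\in Q^\circ(\kappa\pot{u})\,t^\lambda b'$ with $\lambda$ being $M$-dominant and $b'\in G(\kappa\pot{u})$. Then $\varphi(g)\in Q^\circ(\kappa\pot{u})\,t^\nu\varphi(b')$, where $\nu$ is $M$-dominant and $\langle\rho,\nu\rangle=p\langle\rho,\lambda\rangle$. Setting $\epsilon=0$ can only raise the valuation of an element of $R[1/t]$. So $\ell_Q(g)\geq\ell_Q(g_0)$, and
\[
\beta:=\langle\rho,\nu+\mu-\lambda\rangle=\frac d2+(p-1)\,\ell_Q(g)\geq\psi(z).
\]

Apply Proposition~\ref{prop_cells} to the point $\varphi(b')hP_\mu$, to $\nu$, and to $r=1$. By \eqref{eq_level}, the cocharacter it produces is our $\lambda$. The derivations $\partial/\partial\epsilon_i$ extend $k\pot{u}$-linearly to $\kappa\pot{u}$, and they kill $\varphi(b')$. By the chain rule, the columns of $J(h)$ modulo $p$ therefore lie in the image of $dc$. This image also contains $t$ times the tangent space, and $v(\det dc)=\beta$. Hence all maximal minors of the $d\times2d$ matrix $(J(h)\mid t\cdot\mathrm{id})$ over $R$ have valuation at least $\beta$, and this remains true at $\epsilon=0$.

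In other words, the cokernel of $J(h)|_{\epsilon=0}$ over $k\pot{u}/t=O_L/p$ has length at least $e\beta$. The cokernel of $J(h)(\pi,0)$ over $O_L$ is at least as long. By Lemma~\ref{lem_KS}, we get $\jac(f)\geq\beta\geq\psi(z)$.

\emph{The extremal disc.} Choose $L$ with $z\in S_H(L)$, and let $Y_0=h_0\mu(E)b_0$ be the matrix of its image in $\calS$. After changing the trivialization, the level structure of $z$ is $\tau_0t^\lambda$, with $\tau_0\in M(k\pot{u})$ and $\lambda$ being $M$-dominant. Put $t^\nu=\varphi(t^\lambda)$. Then $\psi(z)=\langle\rho,\nu+\mu-\lambda\rangle$, and \eqref{eq_level} reads
\[
t^\nu Y_0=a_0t^\lambda\quad\text{modulo }p,\qquad a_0\in N(k\rpot{u})\,\varphi(\tau_0)^{-1}\tau_0 .
\]
Apply Proposition~\ref{prop_cells} with $\kappa=k$ to $h_0P_\mu$, to $\nu$, and to $r=1$, enlarging $L$ accordingly. Again it returns $\lambda$. Identify the formal neighborhood in $C$ of a preimage of $h_0P_\mu$ with $\Spec R$. Lift the restriction of $c$ to an element $\bar h\in G(R)$ with $\bar h(0)=h_0$, where $(0)$ means evaluation at $\epsilon=0$. Then $t^\nu\bar h\,t^\mu=a\,t^\lambda b'$ for some $a\in Q^\circ(R)$ and $b'\in G(R)$. Put
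\[
\bar b=b'^{-1}b'(0)\,b_0,\qquad a'=a\,a(0)^{-1}a_0,\qquad\bar Y=\bar h\,t^\mu\,\bar b .
\]
We have $\bar Y(0)=Y_0$, $a'(0)=a_0$ and $t^\nu\bar Y=a't^\lambda$. The Lang isogeny of $M$ is \'etale, so there is $\tau\in M(R)$ with $\tau(0)=\tau_0$ such that $\varphi(\tau)^{-1}\tau$ is the $M$-component of $a'$. Then $g=\tau t^\lambda$ satisfies \eqref{eq_level} for $\bar Y$.

By smoothness of $\calG$, we can lift $\bar h,\bar b$ to $h,b\in\calG(\frakS)$ with $h(0)=h_0$ and $b(0)=b_0$. We may still multiply $h$ on the right by root group elements with coordinates in $p\sum_i\frakS_0\epsilon_i$. In this way $J(h)(0)$ can be made equal to any prescribed lift of $J(\bar h)(0)$ to $\frakS_0$. Write $J(\bar h)(0)=P_1\operatorname{diag}(u^{j_i})P_2$ with $P_1,P_2$ invertible. Here $\sum j_i=e\psi(z)$ by Proposition~\ref{prop_cells}(2). We prescribe a lift of the same shape, with the same diagonal factor.

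By Lemma~\ref{lem_KS}, the matrix $Y=h\mu(E)b$ comes from a map $f$ with $\jac(f)=\psi(z)$. By Lemma~\ref{lem_level}, the level structure $g$ turns $f$ into a disc with center $z$. Every specialization of $g=\tau t^\lambda$ has $\ell_Q=\langle\rho,\lambda\rangle$, so $\psi$ is constant on this disc.
\end{proof}

\section{Proof of stability}\label{sec_proof}

We repeatedly use the maximum principle: on a normal flat $O_L$-scheme of finite type, a function on the generic fiber is regular if it is integral at all $O_{\bar F}$-points. The same holds for $O_L\pot{\epsilon}$. In particular, a vertical $\Q$-Cartier divisor is determined by the valuations of its local equations at such points.

\begin{proposition}\label{prop_algebraic}
Let $\Spec A\subset\calS$ be an open subscheme that is \'etale over $\mathbb{G}_{m,W}^d$, and let $\Spec A_H$ be its preimage in $S_H$. For all sufficiently divisible $m$, there are finitely many $a_i\in A_H$, generating the unit ideal, such that
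\[
\min_iv(a_i(z))=-m\,\psi(z)
\]
for every point $z$ of $S_H$ above an $O_{\bar F}$-point of $A$.
\end{proposition}

\begin{proof}
Let $A_j$ be the finite free $A$-algebra obtained by adjoining $p^j$-th roots of $p$ and of the coordinates. The $p$-adic completion $A_\infty$ of their union is perfectoid. Let $\Spec A'$ be the preimage of $\Spec A$ in $S(p)$. Then $A'_\infty=A'\otimes_AA_\infty$ is finite \'etale over $A_\infty[1/p]$, hence perfectoid.

By (P1), there is a $G$-torsor over $A_\infty^\flat$. We embed the vector bundle attached to $V$ as a direct summand in a free module. By (P2), the torsor has a tautological trivialization $g$ over the tilt of $A'_\infty$. The entries $f_i$ of $g^{-1}|_{V_M}$ generate the unit ideal of that tilt. At a continuous point $A'_\infty\to\Cp$ lying above $z$, we have
\[
-2\ell_Q(g_z)=\min_iv(f_i^\sharp),
\]
and the right side is bounded above uniformly. As $\bigcup_jA'\otimes_AA_j$ is dense in $A'_\infty$, we can replace the $f_i^\sharp$ by elements $f_i'$ of some $A'\otimes_AA_j$ without changing this minimum.

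Let $X^q+c_{i1}X^{q-1}+\dots+c_{iq}$ be the characteristic polynomial of $f'_i$ over $A_H$. Every point of $A'\otimes_AA_j$ above $z$ lifts to $A'_\infty$. The theory of the Newton polygon therefore gives
\[
-2\ell_Q(g_z)=\min_{i,l}\,v(c_{il}(z))/l .
\]
We take the elements $p^{-md/2}\,c_{il}^{(p-1)m/2l}$, together with a large power of $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Let $\calX$ be the normalization of $\calS$ in $S_H$. Cover $\calS_k$ by finitely many opens as in Proposition~\ref{prop_algebraic}, and fix an $m$ that works for all of them. Let $\fraka\subset\calO_\calX[1/p]$ be the sheaf of functions $a$ with $v(a(z))\geq-m\psi(z)$ at all integral points. On each chart, $\fraka$ is the integral closure of the fractional ideal $(a_i)$, by the maximum principle on the normalized blow-up of $(a_i)$. In particular, it is coherent.

Let $\calY_0\to\calX$ be the normalized blow-up of $\fraka$. It is projective over $\calS$, and $\fraka\calO_{\calY_0}=\calO(m\Psi)$ is relatively ample. By the reduced fiber theorem, the normalization $\calY$ of $\calY_0\otimes O_L$ has reduced special fiber for $L$ large. Every further base change of $\calY$ is then normal.

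We apply Lemma~\ref{lem_criterion} to $\calL=\calO(mK_\calS+m\Psi)$. Along a disc $f$ in $\calY$ with center $z$, a generator of $\calL$ has valuation $m(\jac(f)-\psi(z))$ at $\epsilon=0$. If $\calZ$ is as in (a), the formal neighborhood of any of its $O_{\bar F}$-points is such a disc. So (a) follows from the inequality in Theorem~\ref{thm_schwarz} and the maximum principle.

For (b), lift a smooth point of $\calY_k$ to an integral point $z$, and take an extremal disc with center $z$, defined over some $L'$. We have to check that it extends to $\calY$. Number the $a_i$ so that $v(a_1(z))$ is minimal. Since $\psi$ is constant on the disc, all $a_i/a_1(z)$ pull back into $O_{L'}\pot{\epsilon}$, and $a_1/a_1(z)$ pulls back to a unit. So $(a_i)$ becomes invertible on the disc. As $O_{L'}\pot{\epsilon}$ is normal, the disc extends to $\calY$.

We conclude that $K_\calY=K_\calS+\Psi$ and that $\calY$ is stable over $\calS$. The same argument applies to its base changes.

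For uniqueness, consider any model that is stable over $\calS$. By local stability, its $j$-canonical forms over an open subset of $\calS$ can be described without reference to the model, for $j$ sufficiently divisible. They are the regular forms on the generic fiber that have order at least $j(e_D-1)$ along every vertical divisorial valuation $D$ centered on that open subset, where $e_D$ is the order of $\pi_L$. The model is the relative $\operatorname{Proj}$ of this algebra.
\end{proof}

\section{Projective models}\label{sec_projective}

We now turn to Theorem~\ref{thm_projective}. Assume that the datum is of Hodge type. Let $\Lambda$ be the representation of $\calG$ that gives the first $p$-adic cohomology of the universal abelian scheme $A$. We write $\omega_A$ for the Hodge line bundle. Let $\calI\to\calG$ be the Iwahori group scheme obtained by dilating along $B$, and put $S_B=B(\Fp)\backslash S(p)$.

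An $\calI$-stable lattice $\Lambda'\subset\Lambda$ defines an isogeny $A\to A'$ over $S_B$. At an integral point, $A'$ has good reduction, and we let $\deg(\Lambda')$ be the valuation of $\omega_{A'}\to\omega_A$. This is the Fargues degree of the kernel. We let $\eta(\Lambda')\in X^*(T)$ be the sum of the weights of the composition factors of $\Lambda/\Lambda'$.

\begin{lemma}\label{lem_degree}
If $z$ is an integral point of $S(p)$ with $g_z\in U(\Cp^\flat)\,t^\lambda\,G(O_{\Cp^\flat})$, then $\deg(\Lambda')=(p-1)\langle\eta(\Lambda'),\lambda\rangle$ at $z$.
\end{lemma}

\begin{proof}
Let $z$ be defined over $L$. Trivialize $\calP_{\frakS_0}$ so that the solution $g$ of $g=\varphi(g)Y$ attached to $z$ lies in $B(k\rpot{u})$. The Breuil--Kisin module of $A$ is $\Lambda\otimes\frakS_0$ with Frobenius $Y^{-1}$. For any abelian scheme over $O_L$, the cokernel of the linearized Frobenius on this module is functorially the module of invariant differentials, see \cite{ALB23}.

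Let $\calO$ be the completed strict henselization of $\frakS_0$ at $(p)$. A trivialization of the \'etale cohomology that lifts $z$ is an element $\tilde g\in\calG(\calO)$ lifting $g$, with $\tilde g=\varphi(\tilde g)Y$. Thus $\tilde g$ and $Y$ lie in $\calI(\calO)$. The Breuil--Kisin module of $A'$ is a free submodule of $\Lambda\otimes\frakS_0$. It is everything after inverting $p$, and over $\calO$ it equals $\tilde g^{-1}(\Lambda'\otimes\calO)=\Lambda'\otimes\calO$. So it is $\Lambda'\otimes\frakS_0$.

Hence $e\deg(\Lambda')$ is the length of the cokernel of $Y^{-1}$ on $\Lambda/\Lambda'\otimes\frakS_0$. We filter $\Lambda/\Lambda'$ by powers of $p$. On the determinant of each graded piece, $\calI_{\Fp}$ acts through a character $\eta$ of $T$ defined over $\Fp$. Modulo $p$ we have $\eta(Y^{-1})=\eta(g^{-1}\varphi(g))=\eta(g)^{p-1}$, and the formula follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_projective}(1)]
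Let $\Kil$ be the Killing form and $\tr$ the trace form of $\Lambda$, both viewed on $X_*(T)_\Q$. Since $\mathbf{G}^{\mathrm{ad}}$ is $\Q$-simple, there is a rational number $c>0$ with $\Kil(x,-)=2c\tr(x,-)$ for all $x$ in the span of the coroots. Up to a common sign, the automorphic line bundles $K_S$ and $\omega_A$ are attached to the characters $\frac12\Kil(\mu,-)$ and $\tr(\mu,-)$. A multiple of $K_S-c\,\omega_A$ therefore comes from a character of $\mathbf{G}_{\mathbb{C}}$ and is flat. Numerical triviality specializes, so $K_\calS\equiv c\,\omega_A$, which is ample. As $\Psi$ is relatively ample, $K_\calS+\theta\Psi$ is ample for small $\theta>0$. It is thus enough to prove that $K_\calS+\theta\Psi$ is nef for some $\theta>1$.

Define $x_0$ in the span of the coroots by $\Kil(x_0,-)=2\rho$. It is dominant and invariant under Frobenius. If $\alpha$ is the highest root of a simple factor, then the Casimir operator on the adjoint representation gives $(\alpha,\alpha+2\rho)=1$ for the dual form. So $\langle\alpha,x_0\rangle<1$. We choose a rational $\theta>1$ such that $x=\theta x_0$ still satisfies $0\leq\langle\alpha,x\rangle\leq1$ for all positive roots $\alpha$.

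Lift $T$ to $\calG$, and let $\Lambda=\bigoplus_a\Lambda^a$ be the grading defined by $x$. For real $r$, the lattice $\Lambda_r=\bigoplus_ap^{\lceil r-a\rceil}\Lambda^a$ is $\calI$-stable by the choice of $x$. It is contained in $\Lambda$ once $r\geq r_0$, for some $r_0$. Summing over the weights $\chi$ of $\Lambda$, we find
\[
\int_{r_0}^{r_0+1}\eta(\Lambda_r)\,dr=\sum_\chi\bigl(r_0+1-\langle\chi,x\rangle\bigr)\chi=(r_0+1)\,\eta(p\Lambda)-\frac{\theta}{c}\,\rho .
\]
The integrand takes finitely many values. Since $\deg(p\Lambda)$ is constant, Lemma~\ref{lem_degree} and \eqref{eq_ell} give
\begin{equation}\label{eq_average}
-c\int_{r_0}^{r_0+1}\deg(\Lambda_r)\,dr=\theta\,\psi_B+\text{constant}.
\end{equation}

Let $A_r$ be the abelian scheme over $S_B$ attached to $\Lambda_r$. Choose a normal projective model $\calY'$ of $S(p)_L$ that dominates $\calY$ and over which all $\gamma^*A_r$, for $\gamma\in M(\Fp)$ and $r_0\leq r\leq r_0+1$, extend to abelian schemes. To construct it, normalize the closure of $S(p)_L$ in the product of $\calY$ with the relevant Siegel moduli schemes. This closure is proper, because good reduction is invariant under isogeny. The Hodge bundles of the $\gamma^*A_r$ are nef. By \eqref{eq_average}, the function $z\mapsto\psi_B(\gamma z)$ comes from a vertical $\Q$-Cartier divisor $\Psi_\gamma$ on $\calY'$, and
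\[
K_\calS+\theta\Psi_\gamma\equiv c\int_{r_0}^{r_0+1}\omega_{\gamma^*A_r}\,dr
\]
is nef. By Lemma~\ref{lem_max}, the divisors $\Psi-\Psi_\gamma$ are effective and have no common point. Every curve $Z\subset\calY'_k$ is therefore not contained in one of them, and for that $\gamma$ we get $(K_\calS+\theta\Psi)\cdot Z\geq(K_\calS+\theta\Psi_\gamma)\cdot Z\geq0$.
\end{proof}

For the rest of the paper, $\calS$ is the Siegel moduli scheme of genus $n$, so that $d=n(n+1)/2$ and $\calO(K_\calS)=\omega_A^{n+1}$. Let $\calS_B$ be the moduli scheme over $W$ of complete isotropic flags $H_\bullet$ in $A[p]$, and put $A_i=A/H_i$ for $0\leq i\leq n$. The isogenies $A\to A_i$ turn
\[
\calL_B=p^{-d}\,\omega_{A_0}\otimes\dots\otimes\omega_{A_n}\subset\omega_A^{n+1}[1/p]
\]
into an invertible sheaf of rational top forms on $\calS_B$.

\begin{proposition}\label{prop_iwahori}
We have $\psi_B=d-\sum_i\deg H_i$. The scheme $\calS_B$ is stable over $\calS$, with canonical sheaf $\calL_B$.
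\end{proposition}

\begin{proof}
Let $\Lambda_i$ be the lattice of $A_i$. Then $\sum_{i=1}^n\eta(\Lambda_i)=\frac{d}{2n}\,\eta(p\Lambda)-\rho$ and $\deg(p\Lambda)=n$, so Lemma~\ref{lem_degree} gives the formula. In other words, $\calL_B=\calO(K_\calS+\Psi)$ for $Q=B$. This sheaf is ample over $\calS$, because $\calS_B$ is finite over the product of the moduli schemes of the $A_i$. By G\"ortz \cite{Gor03}, $\calS_B$ is flat with reduced special fiber, hence normal. It is therefore the normalized blow-up $\calY_0$ of Section~\ref{sec_proof}, and we may take $L=F$.
\end{proof}

Together with Lemma~\ref{lem_max}, this proves \eqref{eq_siegel}.

To deal with the boundary, we use Stroh's toroidal compactification $\overline{\calS}_B$ \cite{Str10a,Str10b}, which extends that of \cite{FC90}. It is proper over $W$, the chain $A_\bullet$ extends to a chain of semiabelian schemes, and a power of the extended sheaf $\calL_B$ is globally generated. Near its boundary $\partial$, it is described by charts, both formally and \'etale locally. Each chart is a toric embedding of a torus torsor over an abelian scheme over the scheme $\calS'_B$ of some genus $n'<n$. The map to $\calS'_B$ records the abelian parts of the Raynaud extensions. On the corresponding stratum, a global section of a power of $\calL_B$ agrees with the constant term of its Fourier--Jacobi expansion, and this term comes from $\calS'_B$.

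\begin{proof}[Proof of Theorem~\ref{thm_projective}(2)]
Choose sections $s_j$ that generate $\calL_B^m$ on $\overline{\calS}_B$. Their translates $\gamma^*s_j$, for $\gamma\in G(\Fp)$, are modular forms on $S(p)$ without common zero on its Satake compactification $S(p)^*$. They define a finite map from $S(p)^*$ to a projective space $\mathbb{P}_F$. Let $\calY^*$ be the normalization of $\mathbb{P}_{O_L}$ in $S(p)^*_L$, with $L$ so large that $\calY^*_k$ is reduced. The $m$-canonical forms $\gamma^*s_j$ generate an ample invertible sheaf $\calL$ on $\calY^*$. Since $n\geq2$, the boundary of $S(p)^*$ has codimension at least $2$, so $\calL=\calO(mK)$ on the generic fiber. That fiber is log canonical, see \cite{Ale96}. It remains to verify the two conditions of Lemma~\ref{lem_criterion}; uniqueness then follows as in Section~\ref{sec_proof}.

\emph{Condition (a).} The charts show that $\overline{\calS}_B$ is normal and that $\partial$ contains no component of its special fiber. The sheaves $\calL_B$ and $\calO(K+\partial)$ agree on $\calS_B$ by Proposition~\ref{prop_iwahori}, and on the generic fiber by the Kodaira--Spencer isomorphism. So they are equal. In a chart, $\calL_B$ is thus generated by a form
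\[
s'\wedge dx_1\wedge\dots\wedge dx_a\wedge d\log q_1\wedge\dots\wedge d\log q_b .
\]
Here $s'$ generates the canonical sheaf of $\calS'_B$, the $x_i$ are local coordinates on the abelian scheme, and the $q_i$ are coordinates on the torus.

Let $\calZ$ be as in (a), and fix $\gamma$. After shrinking $\calZ$ around the generic points of $\calZ_k$, we get from $\gamma$ a map $\calZ\to\overline{\calS}_B$ that sends the generic fiber into $S_B$. Locally on $\calZ$, each $q_i$ is a constant times a unit, so $d\log q_i$ is regular. The pullback of $s'$ is integral at every $O_{\bar F}$-point of $\calZ$. To see this, apply Theorem~\ref{thm_schwarz} in genus $n'$ to all coordinate discs of dimension $n'(n'+1)/2$ through the point. The same argument applies away from $\partial$, with $n'=n$. Hence $\gamma^*s_j$ is regular on $\calZ$.

\emph{Condition (b).} We first show that $A$ has good reduction at each generic point $\zeta$ of $\calY^*_k$. Suppose not, and let $\mathbb{K}$ be the completion of the function field at $\zeta$. For each $\gamma$, the resulting $O_{\mathbb{K}}$-point of $\overline{\calS}_B$ reduces into the boundary. Therefore the point $[\gamma^*s_j]\in\mathbb{P}(\mathbb{K})$ has the same reduction as the point formed by the constant terms.

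The latter point is determined by the abelian part of the Raynaud extension of $A$, with its polarization and level, by finitely many isogenies out of it, and by isogenies of tori. This abelian part has some dimension $n'<n$. So the point is algebraic over a subfield of $\mathbb{K}$ of transcendence degree at most $n'(n'+1)/2<d$ over $L$. The same bound then holds for the transcendence degree of its reduction over $k$. This is absurd, because $\calY^*\to\mathbb{P}_{O_L}$ is finite.

Consequently, a general point of any component of $\calY_k^*$ lifts to an integral point $z$. Relative to a generator of $\calO(mK_\calS)$, the smallest valuation of the $\gamma^*s_j$ at an integral point is $-m\psi$, by Proposition~\ref{prop_iwahori} and Lemma~\ref{lem_max}. This is constant on an extremal disc with center $z$. As in Section~\ref{sec_proof}, the disc therefore extends to $\mathbb{P}_{O_L}$, and then to $\calY^*$ by normality. It satisfies (b).
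\end{proof}

\end{document}
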